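\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\frA}{\mathfrak A}
\newcommand{\frB}{\mathfrak B}
\newcommand{\calV}{\mathcal V}
\newcommand{\calK}{\mathcal K}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Sx}{S^{\mathrm x}}
\newcommand{\Sy}{S^{\mathrm y}}
\newcommand{\Sz}{S^{\mathrm z}}
\newcommand{\tS}{\tilde{\boldsymbol S}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ob}{\bar\omega}

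\title{On the ground states of the $J$--$D$ antiferromagnetic chain\\
for arbitrary spin and arbitrary single-ion anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the infinite Heisenberg antiferromagnetic chain with
single-ion anisotropy $D$ has exactly one translation-invariant ground
state for every spin $S$ and every real $D$. This state is continuous
in $D$. Tasaki obtained these conclusions for $S=1$ and
$|D|\le5\times10^{-9}$. For every $D\ge0$, and more generally whenever
there is no N\'eel order, we prove uniqueness among all ground states,
with no invariance assumption. When there is N\'eel order, the periodic
ground states are exactly the mixtures of two N\'eel states, and any
other pure ground state must be a kink joining them. We do not exclude
such kinks. The results also hold with an exchange anisotropy
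$\Delta>0$ such that $(\Delta-1)D\le0$. The proof combines a spatial
transfer operator with the Lee--Yang theorem. It uses neither a spectral
gap nor numerical input, and it applies at critical points.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The proofs of the Haldane gap by OpenAI
\cite{OpenAIperiodic,OpenAIboundary} rest on concentration estimates
for a spatial transfer operator. Tasaki \cite{Tasaki} deduced from
these estimates that the $S=1$ $J$--$D$ chain has a single
translation-invariant ground state when $|D|\le5\times10^{-9}$, and
that this state is pure, gapped, and continuous in $D$. He left open
uniqueness among all ground states. Gaps on even rings have since been
certified near $D=1/4$ \cite{RS} and at $D=4$ \cite{Lu}, and very
large $D$ is accessible to perturbation theory \cite{Yarotsky}.

The finite criterion used in \cite{Tasaki} implies a gap, so it cannot
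hold at a critical point. The $S=1$ chain is expected to have two such
points, which separate the Haldane phase from the N\'eel phase and from
the large-$D$ phase \cite{CHS}. Yet uniqueness of the
translation-invariant ground state should hold on the whole line, since
translation exchanges the two N\'eel states. We prove this for every
spin. In particular, the model has no first-order transition and does
not dimerize at any $D$. We also remove the assumption of translation
invariance everywhere outside the N\'eel phase.

\medskip
The first observation is that the Hamiltonian, cut off smoothly in a
particular way, is a nonnegative operator once the ground-state energy
density has been subtracted. We call a state a \emph{vacuum} if its
expectation of this operator tends to zero as the cutoff is removed.
Every periodic ground state is a vacuum.

The main observation concerns two distinct pure vacua. We construct a
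third vacuum which has the Lee--Yang property and which dominates their
geometric mean on a family of positive observables. These observables
are affine in each of their parameters. This forces a suitable order
parameter to take exactly two values in the third state, unless all
vacua have the same transverse correlations. A two-valued distribution
produces zeros that the Lee--Yang property forbids.

\medskip
Complete lists of ground states are known for some exactly solvable or
frustration-free chains, among them the XY chain \cite{AM}, the AKLT
chain \cite{Matsui}, and the ferromagnetic XXZ chains \cite{KN}; see
\cite{Ryan} for the $S=1/2$ XXZ chain. Our vacua take the place of the
zero-energy states of frustration-free models. The quantum Lee--Yang
theorem is due to Asano \cite{Asano} and Suzuki and Fisher \cite{SF}.
We use the formulation of Wong, Bravyi, Gosset, and Liu \cite{WBGL}.
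It has recently been applied to spectral gaps in a nonzero field
\cite{RT}. Here the field is zero and the chain may be gapless.

\section{Definitions and main results}

\subsection{The infinite chain and finite chains}

Fix $S\in\{\frac12,1,\frac32,\ldots\}$ and put $d=2S+1$. Let $\frA$ be
the quasi-local algebra of spins of magnitude $S$ on $\bbZ$, and let
$\tau_x$ be the translations. We consider
\begin{equation}
H=\sum_{j\in\bbZ}(h_j+DQ_j),\qquad
h_j=\Sx_j\Sx_{j+1}+\Sy_j\Sy_{j+1}+\Delta\Sz_j\Sz_{j+1},\qquad
Q_j=(\Sz_j)^2,
\end{equation}
always under the condition
\begin{equation}\label{region}
\Delta>0,\qquad(\Delta-1)D\le0.
\end{equation}
The $J$--$D$ chain is the line $\Delta=1$, on which \eqref{region}
allows every $D\in\bbR$. We call $\Delta\le1$, $D\ge0$ the
\emph{easy-plane case}. The rest of \eqref{region}, where $\Delta\ge1$
and $D\le0$, is the \emph{easy-axis case}. We call $H$ \emph{isotropic}
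if $\Delta=1$ and either $D=0$ or $S=1/2$. The uniform $\pi$ rotation
about the $\mathrm y$ axis is denoted by $\kappa$.

A ground state is a state $\omega$ with $\omega(A^*[H,A])\ge0$ for all
local $A$. It is \emph{periodic} if $\omega\circ\tau_p=\omega$ for some
$p\ge1$. Limits of states are weak$^*$ limits. A state of a finite
chain is extended to $\frA$ arbitrarily.

We use the following standard facts \cite{BR}. The ground states form
a compact face of the state space. In the GNS representation of a
ground state $\omega$, with cyclic vector $\Omega$, the dynamics
$\alpha_s$ is generated by an operator $H_\omega\ge0$. The vectors
$A\Omega$ with $A$ local form a core, and
$H_\omega A\Omega=[H,A]\Omega$. A pure state $\theta$ is clustering:
$\theta(A\tau_x(B))-\theta(A)\theta(\tau_x(B))\to0$ as
$|x|\uparrow\infty$.

Let $e_0$ be the ground-state energy per site. On a ring of $N$ sites
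centered at the origin, set
\begin{equation}
H_N^\per=\sum_j(h_j+DQ_j-e_0),\qquad
\mathcal Z_N(\beta)=\Tr e^{-\beta H_N^\per}.
\end{equation}
Write $\rho_{N,\beta}$ for the Gibbs state and $E_N$ for the lowest
eigenvalue. By subadditivity, $E_N$ and its open-chain analogue are
bounded uniformly in $N$; see \cite[Section~5.1]{Tasaki}. The letter
$C$ denotes constants whose values may change.

\subsection{The main theorems and the finite-chain limits}

\begin{theorem}[Translation-invariant uniqueness]\label{T:main}
For every $S$ and every $(\Delta,D)$ satisfying \eqref{region}, $H$ has
exactly one translation-invariant ground state $\ob$. For each
$A\in\frA$, $\ob(A)$ is continuous in $(\Delta,D)$ on this region.
\end{theorem}

Since $\ob(Q_0)$ is a supergradient of the concave function
$D\mapsto e_0$, the energy density of the $J$--$D$ chain is
continuously differentiable on all of $\bbR$.

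\begin{theorem}[Ground states without invariance assumptions]\label{T:all}
Under \eqref{region}, exactly one of the following holds.
\begin{itemize}
\item[(a)] The state $\ob$ is the only ground state of $H$.
\item[(b)] We have $\ob=(\omega_++\omega_-)/2$, where $\omega_\pm$ are
pure ground states with
\[
\omega_\pm\circ\tau_1=\omega_\pm\circ\kappa=\omega_\mp,\qquad
\omega_\pm(\Sz_j)=\pm(-1)^jm,\qquad m>0.
\]
The periodic ground states are exactly the convex combinations of
$\omega_+$ and $\omega_-$. Any pure ground state
$\omega\ne\omega_\pm$ is a kink: $\omega\circ\tau_{2x}$ converges to
one of $\omega_\pm$ as $x\uparrow\infty$ and to the other as
$x\downarrow-\infty$.
\end{itemize}
Alternative (a) holds throughout the easy-plane case. In particular, it
holds for the $J$--$D$ chain with any $D\ge0$.
\end{theorem}

Thus the $S=1$ chain has a unique ground state even at the transition
between the Haldane and large-$D$ phases. The purity proved in
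\cite{Tasaki} shows that (a) also holds for this chain when
$-5\times10^{-9}\le D<0$.

\begin{theorem}[Finite-chain limits]\label{T:finite}
Under \eqref{region}, $\rho_{N,\beta}\to\ob$ whenever $N$ and $\beta$
both tend to infinity; $\beta=\infty$ is allowed. In case (a), all
ground states of finite chains with arbitrary boundary terms converge
to $\ob$, provided these terms recede from every fixed site.
\end{theorem}

\subsection{Organization and the sources of the arguments}

Section~\ref{S:transfer} proves positivity of the weighted
Hamiltonians. Sections~\ref{S:vacua} and \ref{S:sign} establish the
general properties of vacua. Section~\ref{S:LY} constructs the
Lee--Yang vacuum, and Section~\ref{S:unique} proves
Theorem~\ref{T:main}. Section~\ref{S:all} completes the other two
theorems.

The self-adjoint spatial transfer operator is a Gaussian version of
the one in \cite{OpenAIperiodic,Tasaki}. Lemma~\ref{L:positive} is a
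weighted form of Gaussian domination \cite{DLS,FILS}, and resembles the
energy inequalities of conformal field theory \cite{FH}.
Lemma~\ref{L:MW} adapts the known argument against continuous symmetry
breaking in one dimension \cite{PS,Momoi}. Section~\ref{S:sign} starts
from the Marshall sign rule. Lemma~\ref{L:DV} is of Donsker--Varadhan
type \cite{DV}, and Lemma~\ref{L:twist} uses the replica representation
of purity \cite{CC}. The principal new steps are
Propositions~\ref{P:mid} and \ref{P:mono} and the exchange argument of
Section~\ref{S:all}.

\section{The spatial transfer representation and weighted Hamiltonians}
\label{S:transfer}

\subsection{The transfer operator}

Put $\tS=(\Sx,\Sy,\sqrt\Delta\,\Sz)$ and $U=DQ-e_0-\tS\cdot\tS$, so
that
\[
H_N^\per=\frac12\sum_j(\tS_j+\tS_{j+1})^2+\sum_jU_j.
\]
Let $\gamma$ be the standard Gaussian measure on $(\bbR^3)^n$, and let
$\calK=L^2(\gamma)$. For $\beta\ge0$ and $\delta=\beta/n$, define the
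ordered product of single-site matrices
\begin{equation}
w_\beta(\xi,\eta)=\prod_{a=1}^n
\bigl(e^{i\sqrt\delta(\xi_a+\eta_a)\cdot\tS}e^{-\delta U}\bigr).
\end{equation}
For unit vectors $p,q\in\bbC^d$, let $K_\beta^{pq}$ be the operator on
$\calK$ with kernel $\ip p{w_\beta(\xi,\eta)q}$. The kernel is bounded,
so the operator is Hilbert--Schmidt. The matrix $w_\beta$ is symmetric
in $\xi,\eta$ and commutes with the time-reversal antiunitary $\Theta$.
Hence
\begin{equation}\label{adjoint}
(K_\beta^{pq})^*=K_\beta^{\Theta p,\Theta q}.
\end{equation}
In particular $K_\beta=\sum_pK_\beta^{pp}$, summed over an orthonormal
basis, is self-adjoint.

Attach independent Gaussian variables to the bonds of a ring and a
matrix $w_\beta$ to each site. Each of the $n$ time slices averages to
$\one-\delta H_N^\per+O(\delta^2)$. Therefore
\begin{equation}\label{trotter}
\lim_{n\uparrow\infty}\Tr\bigl(K_\beta^{p_1q_1}\cdots K_\beta^{p_Nq_N}\bigr)
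=\ip{p_1\otimes\cdots\otimes p_N}
{e^{-\beta H_N^\per}q_1\otimes\cdots\otimes q_N}.
\end{equation}
For even $N$ we get
$\norm{K_\beta}^N\le\Tr K_\beta^N\to\mathcal Z_N(\beta)\le d^Ne^{-\beta E_N}$.
Taking $N$th roots and letting $N\uparrow\infty$ gives
\begin{equation}\label{Knorm}
\limsup_{n\uparrow\infty}\norm{K_\beta}\le d.
\end{equation}

\subsection{A lower bound for weighted Hamiltonians}

For a finitely supported $f:\bbZ\to[0,\infty)$, define
\begin{equation}
H[f]=\sum_j\{f_jf_{j+1}h_j+f_j^2(DQ_j-e_0)\}.
\end{equation}

\begin{lemma}\label{L:positive}
For every such $f$ and every finitely supported $g:\bbZ\to\bbR$,
\begin{equation}\label{GD}
H[f]-\sqrt\Delta\sum_jg_j(f_j\Sz_j+f_{j+1}\Sz_{j+1})
+\frac12\sum_jg_j^2\ge0.
\end{equation}
In particular, $H[f]\ge0$.
\end{lemma}
\begin{proof}
Let $[\ell,r]$ contain both supports. The left side is the operator
\[
G=\frac12\sum_{j=\ell-1}^r
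\bigl(f_j\tS_j+f_{j+1}\tS_{j+1}-(0,0,g_j)\bigr)^2
+\sum_{j=\ell}^rf_j^2U_j
\]
on the sites of $[\ell,r]$. In the Gaussian representation, the weight
at site $j$ replaces $\beta$ by $\beta f_j^2$. Thus
\[
\Tr e^{-\beta G}=\lim_{n\uparrow\infty}
\ip{1}{K_{\beta f_\ell^2}M_\ell\cdots K_{\beta f_r^2}M_r\,1},
\]
where $1\in\calK$ is the constant function and $M_j$ is multiplication
by the phase $\exp(-i\sqrt\delta\,g_j\sum_a\xi_a^{\mathrm z})$. By
\eqref{Knorm}, $\Tr e^{-\beta G}\le d^{r-\ell+1}$ for every $\beta$.
So $G$ has no negative eigenvalue.
\end{proof}

For a translation-invariant state $\omega$,
\begin{equation}\label{TIenergy}
\omega(H[f])=\omega(h_0+DQ_0-e_0)\sum_jf_j^2
-\frac{\omega(h_0)}2\sum_j(f_{j+1}-f_j)^2.
\end{equation}
This also holds for the ring state $\rho_{N,\infty}$ if $f$ is
supported on $N$ consecutive sites. A tent function $f$ and
Lemma~\ref{L:positive} then give
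\begin{equation}\label{ringenergy}
E_N\ge-C/N.
\end{equation}

Let $\vartheta(x)=\frac\pi2\min\{1,\max\{0,|x|-1\}\}$. For integers
$L\ge1$ put
\begin{equation}
f^L_j=\cos\vartheta(j/L),\qquad H_L=H[f^L]\ge0.
\end{equation}
This operator acts on $\Lambda_L=[-2L,2L]$, and it has the interactions
of $H$ on $[-L,L]$. Suppose that $x_1,\ldots,x_k$ have mutual distances
greater than $4L$, and that $L'\ge2L+\max_i|x_i|$. Then
\begin{equation}\label{IMS}
\sum_{i=1}^k\tau_{x_i}(H_L)\le H_{L'}+\frac{kC_0}L,\qquad
C_0=\frac{\pi^2}4\norm{h_0}.
\end{equation}
Indeed, with $f=f^{L'}$ and $\theta_j=\min_i\vartheta((j-x_i)/L)$, we
have the IMS-type identity
\[
H[f\cos\theta]+H[f\sin\theta]-H[f]
=\sum_jf_jf_{j+1}\{\cos(\theta_{j+1}-\theta_j)-1\}h_j.
\]
The first term is the left side of \eqref{IMS}, the second is
nonnegative, and the right side has norm at most $kC_0/L$.

\section{Vacua and their imaginary-time correlations}\label{S:vacua}

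\subsection{The set of vacua}

A state $\omega$ is a \emph{vacuum} if $\omega(H_L)\to0$ as
$L\uparrow\infty$. Let $\calV$ be the set of vacua. By \eqref{IMS},
$\omega\in\calV$ if and only if $\omega(H_L)\le C_0/L$ for every $L$.
Hence $\calV$ is compact and convex. It is a face of the state space
because $H_L\ge0$, so its extreme points are pure states. It is
invariant under the on-site symmetries of $H$ and, by \eqref{IMS},
under translations.

\begin{lemma}\label{L:vacua}
\begin{itemize}
\item[(i)] Every vacuum $\omega$ is a ground state, and
$H_L\le H_\omega+C_0/L$ in its GNS representation. For local $A$,
\begin{equation}\label{formal}
\lim_{L\uparrow\infty}\omega(A^*H_LA)=\omega(A^*[H,A]).
\end{equation}
\item[(ii)] Every periodic ground state is a vacuum. So is every limit
point of $\rho_{N,\beta}$ as $N,\beta\uparrow\infty$.
\item[(iii)] If $\omega$ is any ground state, every limit point of
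$\omega\circ\tau_x$ as $|x|\uparrow\infty$ is a vacuum.
\end{itemize}
\end{lemma}
\begin{proof}
(i) For a local unitary $B$ and large $L$,
\[
|\omega(BH_L)|^2\le\omega(BH_LB^*)\,\omega(H_L)
=\{\omega(H_L)+\omega(B[H,B^*])\}\,\omega(H_L)\to0.
\]
By linearity, $\omega(BH_L)\to0$ for every local $B$. The choice
$B=A^*A$ gives \eqref{formal}. The other assertions follow from
$H_L\ge0$ and from \eqref{IMS} with $L'\uparrow\infty$.

(ii) Every ground state $\omega$ and every finite interval $I$ satisfy
\begin{equation}\label{interval}
\sum_{j\in I}\omega(h_j+DQ_j-e_0)\le C.
\end{equation}
This is the replacement argument in \cite[Lemma~5.1]{Tasaki}. Sum the
ground-state inequality over $A=|\psi\rangle\langle\sigma|$, where
$\psi$ is a ground vector of the open chain on $I$ and $\sigma$ runs
over an orthonormal basis. The result is that the energy of $\omega$
inside $I$ exceeds the minimum by at most $4\norm{h_0}$.

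For a translation-invariant ground state, \eqref{interval} gives
$\omega(h_0+DQ_0-e_0)\le0$, so $\omega\in\calV$ by \eqref{TIenergy}.
The same applies to the limit points of $\rho_{N,\beta}$, since
$\rho_{N,\beta}(H_N^\per)\le E_N+N\beta^{-1}\log d$. The average of the
translates of a periodic ground state is therefore a vacuum. Since
$\calV$ is a face, the state itself is a vacuum.

(iii) Write $H_L$ as
$\sum_j(f_j^L)^2(h_j+DQ_j-e_0)+\sum_jf_j^L(f_{j+1}^L-f_j^L)h_j$.
The first sum is a convex combination of sums over intervals, and the
second has norm at most $2\norm{h_0}$. So
$\sup_L\omega(H_L)<\infty$ by \eqref{interval}. Since $k$ in
\eqref{IMS} is arbitrary,
$\limsup_{|x|\uparrow\infty}\omega(\tau_x(H_L))\le C_0/L$.
\end{proof}

\subsection{Words}

A \emph{word} is a formal product
\[
W=A_0E(t_1)A_1\cdots E(t_k)A_k,\qquad t_a\ge0,
\]
whose \emph{letters} $A_a$ are local operators. In the GNS
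representation of a vacuum we read $E(t)$ as $e^{-tH_\omega}$, and we
write $\omega(W)=\ip\Omega{W\Omega}$. We write $W_L$ for the local
operator obtained by reading $E(t)$ as $e^{-tH_L}$.

\begin{lemma}\label{L:words}
The map $\omega\mapsto\omega(W)$ is continuous and affine on $\calV$.
Suppose that states $\omega_L$ satisfy $\omega_L(H_L)\to0$ and
$\omega_L\to\omega$ along a sequence $L\uparrow\infty$. Then
$\omega\in\calV$ and $\omega_L(W_L)\to\omega(W)$.
\end{lemma}
\begin{proof}
Let $c_t$ be the Cauchy distribution of width $t$, so that
$e^{-tx}=\int e^{isx}c_t(ds)$ for $x\ge0$. Put
$\mathcal P_t(A)=\int\alpha_s(A)c_t(ds)\in\frA$. For every
$\psi\in\ker H_\omega$ we have
$e^{-tH_\omega}A\psi=\mathcal P_t(A)\psi$. Hence
\begin{equation}\label{hatW}
W\psi=\hat W\psi,\qquad
\hat W=A_0\mathcal P_{t_1}(A_1\mathcal P_{t_2}(\cdots A_k))\in\frA.
\end{equation}
Since $\hat W$ does not depend on $\omega$, the first assertion follows.

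The limit $\omega$ is a vacuum by \eqref{IMS}. The GNS vector
$\Omega_L$ of $\omega_L$ satisfies
$\norm{(e^{isH_L}-\one)\Omega_L}^2\le2|s|\omega_L(H_L)\to0$. Also
$e^{isH_L}Ae^{-isH_L}\to\alpha_s(A)$ in norm for $A\in\frA$, by the
Lieb--Robinson bound. Dominated convergence gives
$\norm{e^{-tH_L}A\Omega_L-\mathcal P_t(A)\Omega_L}\to0$. By induction,
$\norm{(W_L-\hat W)\Omega_L}\to0$.
\end{proof}

Matrix elements of $W$ between vectors of $\ker H_\omega$ are
holomorphic for $\re t_a>0$ and continuous for $\re t_a\ge0$. At
imaginary $t_a$ they become matrix elements of
$\alpha_{s_0}(A_0)\cdots\alpha_{s_k}(A_k)$. A linear relation which
holds for all $t_a\ge0$ therefore also holds for these real-time
products. We refer to this as \emph{continuation}.

\subsection{Rotations about the $\mathrm z$ axis}

\begin{lemma}\label{L:MW}
Every vacuum $\omega$ is invariant under rotations about the
$\mathrm z$ axis and satisfies $\omega(\Sz_j+\Sz_{j+1})=0$. If $H$ is
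isotropic, $\omega$ is invariant under all rotations.
\end{lemma}
\begin{proof}
Put $G=\sqrt\Delta\sum_jg_j(\Sz_j+\Sz_{j+1})$. By \eqref{GD} and
\eqref{formal},
$H_\omega-\varepsilon G+\varepsilon^2\norm g_2^2/2\ge0$ for all real
$\varepsilon$. Evaluate this on $\Omega+\varepsilon\psi$, with $\psi$
in the domain of $H_\omega$. The first order in $\varepsilon$ gives
$\omega(G)=0$. The second order, optimized over multiples of $\psi$,
gives
\[
|\ip\psi{G\Omega}|^2\le\tfrac12\norm g_2^2\,\ip\psi{H_\omega\psi}.
\]
So $G\Omega$ is orthogonal to $\ker H_\omega$, and
$\norm{G\Omega}^4\le\frac12\norm g_2^2\ip{G\Omega}{H_\omega G\Omega}$.

Take $g=f^L/(2\sqrt\Delta)$ and call the resulting operator $G_L$.
Then $\norm g_2^2\le CL$. Since $h_j$ commutes with $\Sz_j+\Sz_{j+1}$,
\[
\ip{G_L\Omega}{H_\omega G_L\Omega}
=\tfrac12\omega([G_L,[H,G_L]])\le C/L.
\]
Thus $G_L\Omega$ is bounded. Each of its weak limit points lies in
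$\ker H_\omega$ and is orthogonal to it, so $G_L\Omega\to0$ weakly. For
local $A$ we obtain
$\omega([\sum_j\Sz_j,A])=\lim_L\omega([G_L,A])=0$, which is the
invariance. In the isotropic case apply this to the rotated vacua.
\end{proof}

\section{Consequences of the sign structure}\label{S:sign}

\subsection{Two product bases}

Define a new frame of spin operators, divided by $S$, by
\[
S\,(X_j,Y_j,Z_j)=
\begin{cases}
(\Sy_j,\ (-1)^j\Sz_j,\ (-1)^j\Sx_j)&\text{in the easy-plane case},\\
(\Sy_j,\ -(-1)^j\Sx_j,\ (-1)^j\Sz_j)&\text{in the easy-axis case}.
\end{cases}
\]
With $J_-=\min\{1,\Delta\}$, $J_+=\max\{1,\Delta\}$, and
$D_+=\max\{D,0\}$, condition \eqref{region} gives
\begin{equation}\label{frame}
\begin{split}
h_j&=S^2(X_jX_{j+1}-J_-Y_jY_{j+1}-J_+Z_jZ_{j+1}),\\
DQ_j&=-S^2(D_+X_j^2+|D|Z_j^2)+\text{constant}.
\end{split}
\end{equation}
The \emph{$\mathrm y$ basis} diagonalizes the $X_j$, with phases such
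that the ladder operators $R_j^\pm=S(Z_j\mp iY_j)$ have nonnegative
entries. The off-diagonal part of $H$ in this basis is
\begin{equation}\label{moves}
-\frac14\sum_j\bigl\{(J_++J_-)R_j^+R_{j+1}^-
+(J_+-J_-)R_j^+R_{j+1}^++|D|(R_j^+)^2+\text{h.c.}\bigr\}.
\end{equation}
The \emph{$\mathrm z$ basis} diagonalizes the $\Sz_j$, with phases such
that $(-1)^jS_j^\pm$ have nonnegative entries.

In either basis $H_L$ is real, with nonpositive off-diagonal entries.
Hence $e^{-tH_L}$ has nonnegative entries and a positive diagonal. For
a vacuum $\omega$, let $\varrho_L$ be its density matrix on
$\Lambda_L$, and define the unit vector
$\varphi_L(\sigma)=\varrho_L(\sigma,\sigma)^{1/2}$. Then
\begin{equation}\label{entry}
|\varrho_L(\sigma,\sigma')|\le\varphi_L(\sigma)\varphi_L(\sigma').
\end{equation}

\begin{lemma}\label{L:sqrt}
In either basis, $\ip{\varphi_L}{H_L\varphi_L}\le\omega(H_L)$, and
$\ip{\varphi_L}{W_L\varphi_L}\to\omega(W)$ for every word with diagonal
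letters.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{entry} and the signs of $H_L$. Let
$t$ be the total time in $W$. Put $\Gamma=e^{-tH_L}$ and
$\Phi(\sigma,\sigma')=\varphi_L(\sigma)\varphi_L(\sigma')$. Multiplying
entrywise and summing over all entries, we have
\[
\sum\Gamma\,(\Phi-\re\varrho_L)\le1-\omega(e^{-tH_L})\le t\,\omega(H_L).
\]
By \eqref{entry}, $|\Phi-\varrho_L|^2\le2\Phi(\Phi-\re\varrho_L)$
entrywise. Since $\sum\Gamma\Phi\le1$, the Cauchy--Schwarz inequality
gives $\sum\Gamma|\Phi-\varrho_L|\le\{2t\,\omega(H_L)\}^{1/2}\to0$.
Finally, $|W_L|\le\Gamma\prod_a\norm{A_a}$ entrywise, and
$\omega(W_L)\to\omega(W)$ by Lemma~\ref{L:words}.
\end{proof}

Let $\frB_{\mathrm z}$ and $\frB_{\mathrm y}$ be the unital
$C^*$-algebras generated by all $\alpha_s(\Sz_j)$ and by all
$\alpha_s(X_j)$, respectively.

\begin{lemma}\label{L:generate}
Each of $\frB_{\mathrm z}$ and $\frB_{\mathrm y}$ contains all local
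operators invariant under rotations about the corresponding axis. If
$H$ is not isotropic, $\frB_{\mathrm y}$ contains all
$\kappa$-invariant local operators.
\end{lemma}
\begin{proof}
Fix an interval $I$ with at least two sites. The algebra contains the
projection $p_\sigma$ onto each basis configuration $\sigma$ on $I$.
Differentiating in time shows that it contains $[H,p_\sigma]$. If an
off-diagonal term of $H$ inside $I$ takes $\sigma'$ to $\sigma$, then
$p_\sigma[H,p_{\sigma'}]p_{\sigma'}$ is a nonzero multiple of
$|\sigma\rangle\langle\sigma'|$. Terms crossing an end of $I$ do not
contribute, since they change at most one site of $I$, by one unit.

The terms which move one unit between neighbors connect all
configurations with the same total. If $H$ is not isotropic,
\eqref{moves} also has terms which change the total by two, and then
all configurations whose totals differ by an even integer are
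connected. Products of the matrix units just found give the claims.
\end{proof}

\subsection{Factorization at large times}

\begin{proposition}\label{P:kernel}
For a pure vacuum $\omega$, $\ker H_\omega=\bbC\Omega$.
\end{proposition}
\begin{proof}
Let $P$ project onto $\ker H_\omega$. By Lemma~\ref{L:vacua}(i), each
unit vector $\psi$ in this space defines a vacuum. Let $W$ have letters
$\one$ and $\Sz_j$. By \eqref{hatW} and Lemma~\ref{L:sqrt} in the
$\mathrm z$ basis, $\ip\psi{W\psi}$ is real. So $PWP$ is self-adjoint.
For two such words, $PWPW'P$ is the strong limit of $PWE(T)W'P$ as
$T\uparrow\infty$, and is also self-adjoint. Hence $PWP$ and $PW'P$
commute. By continuation, the elements of $P\frB_{\mathrm z}P$ commute.

By Lemma~\ref{L:MW}, $PAP$ is unchanged when a local $A$ is averaged
over rotations about the $\mathrm z$ axis. Lemma~\ref{L:generate} now
shows that all elements of $P\frA P$ commute. The representation is
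irreducible, so these elements are weakly dense among the bounded
operators on $\ker H_\omega$. This space is thus one dimensional.
\end{proof}

By Choquet's theorem, each $\nu\in\calV$ is the barycenter of a
probability measure $\mu$ on the pure vacua. We say that $\mu$
represents $\nu$. Lemma~\ref{L:words}, Proposition~\ref{P:kernel}, and
dominated convergence give
\begin{equation}\label{factor}
\lim_{T\uparrow\infty}\nu\bigl(W_1E(T)W_2\cdots E(T)W_n\bigr)
=\int\prod_{i=1}^n\omega(W_i)\,d\mu(\omega)
\end{equation}
for arbitrary words $W_1,\ldots,W_n$.

\subsection{Odd observables}

\begin{lemma}\label{L:odd}
If $\omega(Z_0)=0$ for all vacua, then every vacuum is
$\kappa$-invariant.
\end{lemma}
\begin{proof}
The isotropic case is contained in Lemma~\ref{L:MW}. Otherwise use the
$\mathrm y$ basis. Let $W$ have one letter $Z_0$, all others being
diagonal. Since $Z_0$ has nonnegative entries,
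$|W_L|\le Ce^{-tH_L}Z_0e^{-t'H_L}$ entrywise for suitable $t,t'$. Let
$\omega'$ be a limit point of the vector states $\varphi_L$. By
\eqref{entry} and Lemmas~\ref{L:words} and \ref{L:sqrt}, $\omega'$ is a
vacuum and $|\omega(W)|\le C\omega'(Z_0)=0$. Continuation gives
$\omega(BZ_0B')=0$ for $B,B'\in\frB_{\mathrm y}$.

On an interval containing $0$, every matrix unit which is odd under
$\kappa$ is a multiple of $BZ_0B'$ for two even matrix units $B,B'$. By
Lemma~\ref{L:generate}, $\omega$ vanishes on all odd local operators.
\end{proof}

\section{Vacua with the Lee--Yang property}\label{S:LY}

\subsection{The Lee--Yang property}

A \emph{tilt} is a word $F$ whose letters have the form
$\one+s_aX_{j_a}$ with $-1<s_a<1$. Put $c_F=\prod_a(1-|s_a|)$, and let
$t$ be the total time in $F$. In the $\mathrm y$ basis, which we use
from now on,
\begin{equation}\label{tiltlower}
F_L\ge c_Fe^{-tH_L}\quad\text{entrywise}.
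\end{equation}
Lemma~\ref{L:sqrt} then gives $\omega(F)\ge c_F>0$ for every vacuum.

Fix $0<\lambda<1/2$. A \emph{test word} $W(u)$ may contain, besides the
letters of a tilt, letters $\one+uX_j+\lambda Z_j$, where
\[
u\in\mathcal D_\lambda=\{u\in\bbC:\ |u|<1/2,\ |\im u|<\lambda/2\}.
\]
A vacuum $\nu$ is a \emph{Lee--Yang vacuum} if, for every $\lambda$ and
every test word, the polynomial $\nu(W(u))$ either has no zero in
$\mathcal D_\lambda$ or vanishes identically.

By Hurwitz's theorem, the Lee--Yang vacua form a compact set. They are
also stable under the following reweighting. Suppose that $\mu$
represents a Lee--Yang vacuum and that $b(\omega)=\prod_i\omega(F_i)$
for finitely many tilts. Then
\begin{equation}\label{reweight}
\nu_b=\frac{\int\omega\,b(\omega)\,d\mu(\omega)}{\int b\,d\mu}
\end{equation}
is a Lee--Yang vacuum, by \eqref{factor} and Hurwitz's theorem.

To construct Lee--Yang vacua we use finite chains. Identify $\bbC^d$
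with the symmetric subspace of $2S$ qubits, so that $X,Y,Z$ are the
averages of the Pauli matrices $\sigma^1,\sigma^2,\sigma^3$. The
$\mathrm y$ basis is real in the standard qubit basis. A vector or
matrix with qubit components $v_x$, $x\in\{0,1\}^k$, is called
\emph{Lee--Yang} if $\sum_xv_x\prod_az_a^{x_a}\ne0$ whenever all
$|z_a|<1$. We import the following results of \cite{Asano,SF}; see
\cite[Lemma~1, Corollary~1, and Section~5.2]{WBGL}.
\begin{itemize}
\item[(LY1)] Nonzero limits of Lee--Yang tensors are Lee--Yang. A
Lee--Yang matrix acting on some of the qubits maps a Lee--Yang vector
to a Lee--Yang vector or to zero. Two Lee--Yang vectors satisfy
$\sum_xr^{|x|}v_xv'_x\ne0$ for $0<r<1$, where $|x|=\sum_ax_a$.
\item[(LY2)] The matrix $e^{G}$ is Lee--Yang if $G$ is a sum of
two-qubit terms $\sum_{i=1}^3J_i\sigma^i_a\sigma^i_b$, each with real
coefficients such that $J_3\ge\max\{|J_1|,|J_2|\}$.
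\end{itemize}

\begin{lemma}\label{L:LY}
For a tilt or a test word $W$, the operator $W_L$ preserves the
Lee--Yang vectors of the chain on $\Lambda_L$. If $v_L$ are real
Lee--Yang unit vectors with $\ip{v_L}{H_Lv_L}\to0$, every limit point
of their vector states is a Lee--Yang vacuum.
\end{lemma}
\begin{proof}
All factors of $W_L$ are invertible, so the zero vector does not occur.
The factors $e^{-tH_L}$ are covered by \eqref{frame} and (LY2). So is
the on-site symmetrizer, which is a limit of multiples of matrices in
(LY2) with $J_1=J_2=J_3$.

On symmetric vectors, $\one+uX+\lambda Z$ acts as
$\one+u\sigma^1+\lambda\sigma^3$ on one qubit followed by the
symmetrizer. The polynomial of this $2\times2$ matrix is
$(1+\lambda+uz)+\{u+(1-\lambda)z\}z'$. The first bracket has no zero
for $|z|\le1$, and for $|z|=1$,
\[
|1+\lambda+uz|^2-|u+(1-\lambda)z|^2
=4\lambda+4\re\{z(\lambda\re u+i\im u)\}\ge0.
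\]
By the maximum principle the matrix is Lee--Yang. The same calculation
covers $\lambda=0$ with $u\in(-1,1)$. This proves the first claim.

Letting $r\uparrow1$ in (LY1) shows that $\ip{v_L}{W_L(u)v_L}$ is
zero-free on $\mathcal D_\lambda$ or identically zero.
Lemma~\ref{L:words} and Hurwitz's theorem give the second claim.
\end{proof}

\subsection{Two inequalities for nonnegative matrices}

For a nonnegative unit vector $\varphi$, let $\bbE_\varphi$ denote the
average over its support with weights $\varphi(\sigma)^2$. Functions,
products, and quotients of vectors are taken entrywise.

\begin{lemma}\label{L:DV}
Let $v$ be a nonnegative vector which is positive on the support of
$\varphi$. Let $B$ have nonnegative entries and a positive diagonal.
Then
\begin{align}
\bbE_\varphi\log(e^{-tH_L}v/v)&\ge-t\ip\varphi{H_L\varphi},\label{DV1}\\
\bbE_\varphi\log(BB^*v/v)&\ge2\,\bbE_\varphi\log(B\varphi/\varphi).\label{DV2}
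\end{align}
\end{lemma}
\begin{proof}
Put $w=e^{-tH_L}v$. The $t$-derivative of the left side of \eqref{DV1}
is $-\bbE_\varphi(H_Lw/w)$. On the support of $\varphi$,
\[
\varphi(\sigma)^2\frac{w(\sigma')}{w(\sigma)}
+\varphi(\sigma')^2\frac{w(\sigma)}{w(\sigma')}
\ge2\varphi(\sigma)\varphi(\sigma').
\]
The off-diagonal entries of $-H_L$ are nonnegative, so the derivative
is at least $-\ip\varphi{H_L\varphi}$.

For \eqref{DV2}, put $v'=\varphi^2/(BB^*v)$ on the support of $\varphi$
and $v'=0$ elsewhere. Two applications of the Cauchy--Schwarz
inequality, the first of them entrywise, give
\[
1=\ip{B^*v'}{B^*v}\ge\norm{B^*\sqrt{vv'}}^2
\ge\ip{B\varphi}{\sqrt{vv'}}^2
=\Bigl\{\bbE_\varphi\Bigl[\frac{B\varphi}\varphi
\sqrt{\frac v{BB^*v}}\Bigr]\Bigr\}^2.
\]
Take logarithms and use Jensen's inequality.
\end{proof}

\subsection{A Lee--Yang vacuum between two pure vacua}

\begin{proposition}\label{P:mid}
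For any two pure vacua $\omega_0,\omega_1$ there is a Lee--Yang vacuum
$\nu$ such that
\begin{equation}\label{mid}
\nu(F)\ge\sqrt{\omega_0(F)\,\omega_1(F)}\qquad\text{for every tilt }F.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: a variational problem.}
Let $\varphi_L^0,\varphi_L^1$ be the vectors of Lemma~\ref{L:sqrt} for
$\omega_0,\omega_1$. Among nonnegative Lee--Yang unit vectors on
$\Lambda_L$, let $v_L$ maximize
\[
\mathcal J(v)=\frac12\sum_{i=0,1}\bbE_{\varphi_L^i}\log v.
\]
The set is compact and $\mathcal J$ is upper semicontinuous. The
maximum is finite, because the vector with all $Z_j=1$ is Lee--Yang and
strictly positive. In particular, $v_L$ is positive on both supports.

For any tilt $F$, the vector $F_Lv_L/\norm{F_Lv_L}$ is a competitor by
Lemma~\ref{L:LY}. Therefore
\begin{equation}\label{maximal}
\log\norm{F_Lv_L}\ge
\frac12\sum_{i=0,1}\bbE_{\varphi_L^i}\log(F_Lv_L/v_L).
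\end{equation}
Take $F=E(t)$, use \eqref{DV1}, and differentiate at $t=0$. This gives
\[
\ip{v_L}{H_Lv_L}\le\tfrac12\{\omega_0(H_L)+\omega_1(H_L)\}\to0.
\]
Along a subsequence, $v_L$ thus converges to a Lee--Yang vacuum. Let
$\mu$ represent it.

\emph{Step 2: a fourth-moment inequality.}
Fix a tilt $F$ and put $B=(E(T)FE(T))_L$. We take limits in the order
$L\uparrow\infty$, then $T\uparrow\infty$. Fix $i$, and abbreviate
$\varphi=\varphi_L^i$ and $a=\omega_i(F)$. Put $y=B\varphi/\varphi$ and
$y'=e^{-tH_L}\varphi/\varphi$, where $t$ is the total time in $B$. By
Lemma~\ref{L:sqrt} and Proposition~\ref{P:kernel},
\[
\bbE_\varphi|y-a|^2\le\norm{B\varphi-a\varphi}^2\to0.
\]
Since $\bbE_\varphi y'\le1$, \eqref{DV1} gives
$\bbE_\varphi(y'-1-\log y')\le t\,\omega_i(H_L)\to0$. By
\eqref{tiltlower}, $y\ge c_Fy'$. Treating $y'\ge1/2$ and $y'<1/2$
separately, we find
\[
\log(y/a)\ge-C\{|y-a|+(y'-1-\log y')\},
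\]
where $C$ depends only on $a$ and $c_F$. Hence
$\liminf\bbE_\varphi\log y\ge\log a$.

The matrix $BB^*$ again comes from a tilt. By \eqref{maximal} and
\eqref{DV2}, $\liminf\norm{BB^*v_L}\ge\omega_0(F)\omega_1(F)$. By
Lemma~\ref{L:words} and \eqref{factor},
$\norm{BB^*v_L}^2\to\int\omega(F)^4d\mu$. In terms of
\[
b_F(\omega)=\frac{\omega(F)}{\sqrt{\omega_0(F)\omega_1(F)}},
\]
we have proved $\int b_F^4\,d\mu\ge1$. Apply this to
$F_1E(T)F_2\cdots E(T)F_n$ and let $T\uparrow\infty$. It follows that
\begin{equation}\label{sup}
\norm{b_{F_1}\cdots b_{F_n}}_{L^\infty(\mu)}\ge1
\qquad\text{for all tilts }F_1,\ldots,F_n.
\end{equation}

\emph{Step 3: reweighting.}
Fix tilts $F_1,\ldots,F_r$ and $0<\varepsilon<1$. We claim that some
finite product $b$ of the $b_{F_i}$, possibly empty, satisfies
\[
\int b\,b_{F_i}\,d\mu\ge(1-\varepsilon)\int b\,d\mu
\qquad(i=1,\ldots,r).
\]
Otherwise, appending one factor at a time gives products $b^{(n)}$ of
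$n$ factors with $\int b^{(n)}d\mu\le(1-\varepsilon)^n$. Along a
subsequence the frequency of $b_{F_i}$ converges to some $q_i$. Put
$b_*=\prod_ib_{F_i}^{q_i}$. Each $\log b_{F_i}$ is bounded, so
$b^{(n)}=b_*^ne^{o(n)}$ uniformly along this subsequence. Hence
$\norm{b_*}_{L^\infty(\mu)}=\lim\norm{b_*}_{L^n(\mu)}\le1-\varepsilon$.
Then $\norm{b^{(n)}}_{L^\infty(\mu)}<1$ for some large $n$, contrary to
\eqref{sup}.

The Lee--Yang vacuum $\nu_b$ of \eqref{reweight} thus satisfies
\eqref{mid} for $F_1,\ldots,F_r$, up to a factor $1-\varepsilon$.
Compactness of the set of Lee--Yang vacua completes the proof.
\end{proof}

\section{Uniqueness among translation-invariant ground states}
\label{S:unique}

\subsection{All vacua have the same transverse correlations}

A \emph{monomial} of degree $k$ is a word
$M=X_{j_1}E(t_1)X_{j_2}\cdots E(t_{k-1})X_{j_k}$.

\begin{proposition}\label{P:mono}
For every monomial $M$, $\omega(M)$ is constant on $\calV$.
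\end{proposition}
\begin{proof}
Suppose not, and let $M$ be a counterexample of the least degree $k$.
Lemma~\ref{L:MW} gives $\omega(X_j)=0$, so $k\ge2$. Choose pure vacua
$\omega_0$ and $\omega_1$ at which the real function $\omega(M)$ takes
its minimum $m_0$ and its maximum $m_1>m_0$. Let $\nu$ be given by
Proposition~\ref{P:mid}, and let $\mu$ now represent $\nu$.

\emph{Step 1: $\omega(M)$ takes only two values.}
In the word $ME(T)M$, replace the $a$th letter $X_j$ by $\one+s_aX_j$,
for $a=1,\ldots,2k$. Call the resulting tilt $F(s)$. The real
polynomials
\[
p=\frac{\omega_1(F)-\omega_0(F)}2,\qquad
q=\frac{\omega_1(F)+\omega_0(F)}2,\qquad r=q-\nu(F)
\]
are affine in each $s_a$. We have $q(0)=1$ and $r(0)=0$. By minimality
of $k$, $p$ has no terms of degree less than $k$. From \eqref{mid},
$q-r\ge\sqrt{q^2-p^2}\ge q-p^2/q$. Thus $r\le p^2/q$ near $s=0$.

Let subscripts denote homogeneous parts. If the lowest nonzero part of
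$r$ had degree less than $2k$, scaling would show that it is
nonpositive everywhere. This is impossible, because its average over
the signs of the $s_a$ is zero. So $r=c\,s_1\cdots s_{2k}$ for some
$c$, and
\begin{equation}\label{poly}
c\,s_1\cdots s_{2k}\le p_k(s)^2\qquad(s\in\bbR^{2k}).
\end{equation}
In particular, $\nu(M)=(m_0+m_1)/2$.

The coefficient of $s_1\cdots s_k$ in $p_k$ is $(m_1-m_0)/2\ne0$. The
coefficient of $s_1\cdots s_{k-1}s_{2k}$ is obtained from it by
increasing $t_{k-1}$ by $x=T+\sum_at_a$. As a function of $x$, it is
analytic for $x>0$, continuous at $0$, and nonzero there. It is
therefore nonzero along some sequence $T\uparrow\infty$.

Fix such a $T$ and set $s_{k+1}=0$. Since $k\ge2$, both of these terms
survive. So $p_k=s_kp'+p''$, where $p'$ and $p''$ are nonzero
polynomials in the other $2k-2$ variables. Choose nonzero values of
these variables with $p'p''\ne0$, and put $s_k=-p''/p'$. Now let
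$s_{k+1}$ vary. The right side of \eqref{poly} is $O(s_{k+1}^2)$, while
the left side is $c\,s_{k+1}$ times a nonzero number. Hence $c=0$.

Thus $\nu$ agrees with $(\omega_0+\omega_1)/2$ on $ME(T)M$ along our
sequence. By \eqref{factor},
$\int\omega(M)^2d\mu=(m_0^2+m_1^2)/2$. Together with the value of
$\nu(M)$, this gives
\[
\int\{\omega(M)-m_0\}\{m_1-\omega(M)\}\,d\mu=0.
\]
The integrand is nonnegative. So $\omega(M)$ equals $m_0$ or $m_1$,
each with probability $1/2$.

\emph{Step 2: a forbidden zero.}
In $M$, replace each of the first $k-1$ letters $X_j$ by $\one+X_j/2$,
and replace the last by $\one+uX_{j_k}+\lambda Z_{j_k}$. By minimality
of $k$, the resulting test word satisfies
\[
\omega(W(u))=a\{1+u(a'+a''\omega(M))+\lambda\zeta(\omega)\},
\]
where $a>0$, $a'\in\bbR$, and $a''>0$ do not depend on $\omega$, and
$\zeta$ is a bounded continuous function. By \eqref{factor} and
Hurwitz's theorem, $\int\omega(W(u))^nd\mu$ is zero-free on
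$\mathcal D_\lambda$ or identically zero.

Put $u=z/n$ and $\lambda=\ell/n$ with $\ell>0$, divide by $a^n$, and
let $n\uparrow\infty$. The locally uniform limit is
\[
e^{a'z}\{g_0(\ell)e^{a''m_0z}+g_1(\ell)e^{a''m_1z}\},\qquad
g_i(\ell)=\int_{\omega(M)=m_i}e^{\ell\zeta(\omega)}d\mu.
\]
It is zero-free or identically zero on the strip $|\im z|<\ell/2$. Each
$g_i$ is entire with $g_i(0)=1/2$, so there are arbitrarily large
$\ell$ with $g_0(\ell)g_1(\ell)\ne0$. For these $\ell$ the limit is not
identically zero, and its zeros lie on a vertical line with spacing
$2\pi/\{a''(m_1-m_0)\}$. Once $\ell$ exceeds this spacing, one of them
lies in the strip. This is a contradiction.
\end{proof}

\subsection{The list of vacua}

By Proposition~\ref{P:mono} and continuation, all vacua agree on
$\frB_{\mathrm y}$. If $H$ is isotropic, they coincide by
Lemmas~\ref{L:MW} and \ref{L:generate}. Suppose that $H$ is not
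isotropic. Then all vacua agree on $\kappa$-invariant operators. If
moreover $\omega(Z_0)=0$ for all of them, they coincide by
Lemma~\ref{L:odd}. This always happens in the easy-plane case, by
Lemma~\ref{L:MW}.

In the remaining case $Z_0=\Sz_0/S$, and there is a pure vacuum
$\omega_+$ with $m=\omega_+(\Sz_0)>0$. Put
$\omega_-=\omega_+\circ\kappa$. Lemma~\ref{L:MW} gives
$\omega_\pm(\Sz_j)=\pm(-1)^jm$. These two pure states differ at
infinity, so their representations are inequivalent. Every vacuum
satisfies
\[
\omega\le\omega+\omega\circ\kappa=\omega_++\omega_-,
\]
and is therefore a convex combination of $\omega_+$ and $\omega_-$. The
pure vacuum $\omega_\pm\circ\tau_1$ is identified as $\omega_\mp$ by
its magnetization. We conclude that
\begin{equation}\label{list}
\calV=\{\ob\}\qquad\text{or}\qquad
\calV=\{t\omega_++(1-t)\omega_-:0\le t\le1\}.
\end{equation}
In the second case put $\ob=(\omega_++\omega_-)/2$.

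\begin{proof}[Proof of Theorem~\ref{T:main}]
By Lemma~\ref{L:vacua} and \eqref{list}, $\calV$ is nonempty and is
exactly the set of periodic ground states. In both cases $\ob$ is its
only translation-invariant element. Continuity follows as in
\cite{Tasaki}: along a convergent sequence of parameters, every limit
point of $\ob$ is a translation-invariant ground state for the limiting
parameters.
\end{proof}

Lemma~\ref{L:vacua}(ii) now also gives the first assertion of
Theorem~\ref{T:finite}.

\section{Ground states without translation invariance}\label{S:all}

By Lemma~\ref{L:vacua}(iii), an arbitrary ground state looks like a
vacuum far from the origin. We shall exchange a long segment of it with
the same segment of a vacuum, and show that the two junctions can be
repaired at arbitrarily small cost in energy.

\subsection{The energy of a crossing}

Consider two copies of the chain, with primes on the spins of the
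second, and put $H^{(2)}=H\otimes\one+\one\otimes H$. The perturbation
\[
V=\tS_0\cdot\tS_1'+\tS_0'\cdot\tS_1-\tS_0\cdot\tS_1-\tS_0'\cdot\tS_1'
\]
joins the left half of each copy to the right half of the other. For a
product $\theta$ of two ground states, $H^{(2)}_\theta$ denotes the GNS
Hamiltonian.

\begin{lemma}\label{L:twist}
$\inf\operatorname{spec}\bigl(H^{(2)}_{\ob\otimes\ob}+V\bigr)\le0$.
\end{lemma}
\begin{proof}
Fix $\beta>0$ and $N\ge2$, and let $\beta'>2\beta$. Since
$\mathcal Z_M(\beta')\ge e^{-\beta'E_M}$ is bounded away from zero as
$M$ varies, we can choose an even $M\ge\max\{4,\beta'\}$ with
\begin{equation}\label{choiceM}
\mathcal Z_{M+2N}(\beta')\ge\mathcal Z_M(\beta')/2.
\end{equation}
Divide imaginary time into two intervals, of lengths $\beta$ and
$\beta'-\beta$, with $n$ slices in each. The transfer operator is
\[
K=\sum_{p,q}K_\beta^{pq}\otimes K_{\beta'-\beta}^{qp}
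\qquad\text{on }\calK\otimes\calK.
\]
It is self-adjoint, and $\Tr K^M\to\mathcal Z_M(\beta')$ as
$n\uparrow\infty$. Expand $K^N=\sum_ia_i\otimes b_i$ into its $d^{2N}$
terms. By \eqref{adjoint} and \eqref{trotter}, for every $k\ge1$,
\[
\limsup_{n\uparrow\infty}\Tr a_i^*a_i\le e^{-\beta E_{2N}},\qquad
\limsup_{n\uparrow\infty}\Tr(b_i^*b_i)^k\le e^{-(\beta'-\beta)E_{2Nk}}.
\]
Taking roots and letting $k\uparrow\infty$ shows that
$\limsup_n\norm{b_i}\le1$.

Let $\varrho$ be the partial trace of the density matrix $K^M/\Tr K^M$
over the second factor. Since
$K^{2N}\le d^{2N}\sum_ia_i^*a_i\otimes b_i^*b_i$,
\[
\frac{\Tr K^{M+2N}}{\Tr K^M}
\le d^{2N}(\Tr\varrho^2)^{1/2}\sum_i\norm{b_i}^2\Tr a_i^*a_i.
\]
The kernel integral for $\Tr\varrho^2$ describes two rings. During the
first time interval, the right end of each shares its Gaussian variable
with the left end of the other. During the second, each ring closes on
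itself. Label the sites so that the crossing is at the bond $(0,1)$,
and let $G$ be the Hamiltonian of the two uncoupled rings. Letting
$n\uparrow\infty$ and using \eqref{choiceM} and \eqref{ringenergy}, we
obtain
\begin{equation}\label{replica}
\frac{\Tr\bigl(e^{-\beta(G+V)}e^{-(\beta'-\beta)G}\bigr)}
{\Tr e^{-\beta'G}}\ge\frac14d^{-8N}e^{-C\beta/N},
\end{equation}
with $C$ independent of $\beta$, $\beta'$, and $N$.

For each pair of orthonormal eigenvectors $\chi$ of $G$ and $\chi'$ of
$G+V$, with eigenvalues $E$ and $E'$, place the mass
$|\ip{\chi'}\chi|^2e^{-\beta'E}/\Tr e^{-\beta'G}$ at $E'-E$. This
defines a probability measure $\mathsf m_{\beta'}$, and the left side
of \eqref{replica} is $\int e^{-\beta x}d\mathsf m_{\beta'}$. The
Fourier transform of $\mathsf m_{\beta'}$ is the Gibbs expectation of
$e^{is(G+V)}e^{-isG}$.

Let $\beta'\uparrow\infty$, so that $M\uparrow\infty$ too. The operator
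$e^{is(G+V)}e^{-isG}$ converges in norm to its infinite-chain
counterpart by the Lieb--Robinson bound. The Gibbs state converges to
$\ob\otimes\ob$. Hence $\mathsf m_{\beta'}$ converges weakly to the
spectral measure $\mathsf m$ of $H^{(2)}_{\ob\otimes\ob}+V$ in the GNS
vector. H\"older's inequality for traces gives
\[
\int e^{-2\beta x}d\mathsf m_{\beta'}
\le\Bigl(\frac{\Tr e^{-\beta'(G+V)}}{\Tr e^{-\beta'G}}\Bigr)^{2\beta/\beta'}
\le e^{2\beta\norm V},
\]
so $e^{-\beta x}$ is uniformly integrable. Therefore
$\int e^{-\beta x}d\mathsf m\ge\frac14d^{-8N}e^{-C\beta/N}$ for all
$\beta$ and $N$. Letting $\beta\uparrow\infty$ gives
$\inf\operatorname{supp}\mathsf m\le C/N$, and $N$ is arbitrary.
\end{proof}

\subsection{Exchanging a segment}

\begin{proposition}\label{P:swap}
Let $\omega$ be a pure ground state. Suppose that
$\omega\circ\tau_{2x}$ has limit points $\omega^{\rm l}$ as
$x\downarrow-\infty$ and $\omega^{\rm r}$ as $x\uparrow\infty$ which
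both give positive weight, in \eqref{list}, to the same pure vacuum
$\omega_*$. Then $\omega$ is a vacuum.
\end{proposition}
\begin{proof}
The GNS representation of $\ob\otimes\ob$ is the direct sum of those of
the products of two pure vacua. The bound of Lemma~\ref{L:twist} holds
in at least one summand. Since $\kappa\otimes\kappa$ preserves $V$, we
may take this summand to be $\omega_*\otimes\omega'$ for some pure
vacuum $\omega'$. It is also a summand for
$\omega^{\rm l}\otimes\omega'$ and for $\omega^{\rm r}\otimes\omega'$.
Local vectors form a core. So for $\varepsilon>0$ and
$\#\in\{\rm l,r\}$ there is a local operator $A_\#$ of the doubled
chain with
\[
(\omega^\#\otimes\omega')(A_\#^*A_\#)=1,\qquad
(\omega^\#\otimes\omega')(B_\#)\le\varepsilon,\qquad
B_\#=A_\#^*[H^{(2)},A_\#]+A_\#^*VA_\#.
\]

For even $a<b$, let $\Sigma$ exchange the two copies on $[a+1,b]$.
Conjugation by $\Sigma$ adds $\tau_a(V)+\tau_b(V)$ to $H^{(2)}$. Put
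$A=\Sigma\,\tau_a(A_{\rm l})\tau_b(A_{\rm r})$. For large $-a$ and $b$,
\begin{align*}
A^*[H^{(2)},A]&=\tau_a(B_{\rm l})\,\tau_b(A_{\rm r}^*A_{\rm r})
+\tau_a(A_{\rm l}^*A_{\rm l})\,\tau_b(B_{\rm r}),\\
A^*(\one\otimes H_L)A&=(H_L\otimes\one)\,
\tau_a(A_{\rm l}^*A_{\rm l})\,\tau_b(A_{\rm r}^*A_{\rm r}).
\end{align*}
Let $\theta=\omega\otimes\omega'$. We have $H_\omega\ge0$, and
$H_L\le H_{\omega'}+C_0/L$ by Lemma~\ref{L:vacua}(i). Hence
\[
\theta\bigl(A^*(\one\otimes H_L)A\bigr)
\le\theta\bigl(A^*[H^{(2)},A]\bigr)+\frac{C_0}L\,\theta(A^*A).
\]
Let $b\uparrow\infty$ and then $a\downarrow-\infty$ along the sequences
defining $\omega^{\rm r}$ and $\omega^{\rm l}$. The pure state $\theta$
is clustering, and $\omega'$ is invariant under even translations. The
inequality becomes $\omega(H_L)\le2\varepsilon+C_0/L$. Since
$\varepsilon$ is arbitrary, $\omega\in\calV$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:all} and \ref{T:finite}]
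Suppose that $\calV=\{\ob\}$. By Lemma~\ref{L:vacua}(iii),
Proposition~\ref{P:swap} applies to every pure ground state, which
therefore equals $\ob$. The Krein--Milman theorem gives (a). Every
limit point of finite-chain ground states with receding boundary terms
is a ground state, so the second assertion of Theorem~\ref{T:finite}
follows.

In the other case of \eqref{list}, only the statement about kinks
remains. Let $\omega\ne\omega_\pm$ be a pure ground state. It is not a
vacuum. By Proposition~\ref{P:swap}, no left limit point of
$\omega\circ\tau_{2x}$ shares a pure component with any right limit
point. All left limit points are then equal to one of $\omega_\pm$, and
all right limit points are equal to the other.
\end{proof}

\section{Discussion}

We have determined the periodic ground states of the $J$--$D$ chain for
every $S$ and $D$, and all of its ground states outside the N\'eel
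phase. The argument does not decide which of these states are gapped.
It does not locate the onset of N\'eel order, and it gives no rate of
convergence. The gap and the rates proved in \cite{Tasaki} near $D=0$
are independent of our results.

One question separates Theorem~\ref{T:all} from a complete
classification: whether a kink can be a ground state in case (b). We
expect that it cannot, because a kink should lower its energy by
spreading out. Datta and Kennedy \cite{DK} established such an
instability for the strongly anisotropic $S=1/2$ chain. We have not
proved it throughout the N\'eel phase.

The condition $(\Delta-1)D\le0$ enters only through \eqref{frame},
where both anisotropies must favor the same component $Z$. Some
condition of this kind appears to be necessary. Numerical work
\cite{CHS} finds a first-order transition between the N\'eel and
large-$D$ phases when $\Delta$ and $D$ are both large and positive.

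\end{document}
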